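\documentclass{amsart}
\usepackage{amssymb}

\def\BZ{{\mathbb Z}}
\def\BQ{{\mathbb Q}}
\def\BR{{\mathbb R}}
\def\BC{{\mathbb C}}
\def\BP{{\mathbb P}}
\def\zz{{\BZ/2}}
\def\xr{X(\BR)}
\def\xc{X(\BC)}
\def\yr{Y(\BR)}
\def\yc{Y(\BC)}
\def\alg{\mathrm{alg}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cl}{\operatorname{cl}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\begin{document}

\title[General real threefolds]{Algebraic cycles and topology\\ of general real threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the algebraic homology of the real part of a very general real hypersurface $X\subset\BP^4$ of degree at least $6$, whatever its topology: the classes of real algebraic curves in $H_1(\xr,\zz)$ are the multiples of the plane section. This is a case of a Noether--Lefschetz theorem for real hypersurface sections of any nonsingular projective variety of even dimension at least $4$. We deduce that the algebraic homology of a very general variety can change within a real deformation class. In fact, every closed semialgebraic set is the locus where the homology is totally algebraic in some smooth projective family of real rational varieties.
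\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $X$ be a nonsingular projective variety of dimension $n$ over $\BR$. By Borel and Haefliger \cite{BH}, a subvariety of dimension $i$ has a fundamental class in $H_i(\xr,\zz)$. These classes generate a subgroup $H_i^\alg(\xr,\zz)$, whose Poincar\'e dual is written $H^{n-i}_\alg(\xr,\zz)$. We call $X$ \emph{totally algebraic} if all the homology of $\xr$ is obtained in this way. This paper is concerned with two problems:

-- to determine the groups $H_i^\alg(\xr,\zz)$ for a natural class of varieties,

-- to describe how they vary when $X$ is deformed.

For surfaces both problems reduce to Hodge theory, by the real form of the Lefschetz theorem on $(1,1)$-classes \cite{Kr}. If $H^2(X,\cO_X)=0$ the Hodge condition is empty, and the answer depends only on the action of complex conjugation on $\xc$. Thus Mangolte and van Hamel \cite{MvH} showed that on a real Enriques surface a class in $H_1(\xr,\zz)$ is algebraic exactly when it is orthogonal to $w_1(\xr)$.

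Benoist and Wittenberg \cite{BW} extended this result to all surfaces of geometric genus zero. They also introduced the \emph{real integral Hodge conjecture}, a property which $X$ may or may not have, and under which the same description holds for curves in any dimension. If $\xc$ is simply connected and $H^2(X,\cO_X)=0$, this property implies
\begin{equation}\label{eq hodge}
H_1^\alg(\xr,\zz)=H_1(\xr,\zz),
\end{equation}
see \cite[Th.~A]{BW}. For $1$-cycles it is established for several classes of uniruled threefolds in \cite{BW2}, and for rationally connected varieties in the recent preprint \cite{Wu}. In the other direction, \cite[\S4]{BW} contains an example of a nonalgebraic class that neither Hodge theory nor topology accounts for. It is obtained by specialization to positive characteristic.

Here we compute $H_1^\alg$ for very general threefolds in $\BP^4$, in every real deformation class of degree at least $6$, and find that it is as far from \eqref{eq hodge} as it can be. There is a difficulty peculiar to $\BR$. Over $\BC$, a curve on a very general member of a family specializes to every member, so one can argue on a well-chosen degenerate fibre, as Koll\'ar does in \cite{Ko}. A real curve may stay real only over a small open set of parameters, far from any degenerate fibre. We will see that this is not only a defect of the method: algebraicity really can be lost along a deformation.

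\subsection{Main results}

Let $h$ denote the generator of $H^1(\BP^N(\BR),\zz)$, and also its restriction to any subset.

\begin{theo}\label{theo main}
Let $k\ge2$, and let $X\subset\BP^{2k}$ be a real hypersurface of degree $d\ge 2k+2$ whose coefficients are algebraically independent over $\BQ$. Then $H^i_\alg(\xr,\zz)$ is generated by $h^i$ for every $i\le k$.

In particular, if $X\subset\BP^4$ and $d\ge6$, then $H_1^\alg(\xr,\zz)$ is generated by the class of a plane section.
\end{theo}

\noindent
The case $i<k$ follows from the Lefschetz hyperplane theorem, so the point is the case $i=k$. For threefolds the theorem gives all the groups $H_i^\alg$, since $H_0$ is always algebraic. The hypersurfaces in the statement are dense in the space of real hypersurfaces, so there is no restriction on the topology of $\xr$. For example:

\begin{cor}\label{cor main}
Every closed smooth hypersurface $M\subset\BR^4$ is isotopic in $\BP^4(\BR)$ to the real part of a nonsingular hypersurface $X\subset\BP^4$ with
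$$H_1^\alg(\xr,\zz)=H_2^\alg(\xr,\zz)=0.$$
\end{cor}

More generally, let $Y$ be a nonsingular, geometrically irreducible projective variety over $\BR$ with a very ample line bundle $L$. Fix a finitely generated field $K_0\subset\BR$ over which $Y$ and $L$ are defined. A real member $X$ of $|L^d|$ is \emph{very general} if it lies in no proper closed subvariety of $|L^d|$ defined over $K_0$.

\begin{theo}\label{theo ambient}
Suppose that $\dim Y=2k\ge4$. There is an integer $d_0$ such that for $d\ge d_0$ and for every very general real $X\in|L^d|$, the group $H^k_\alg(\xr,\zz)$ is contained in the image of the restriction
$$H^k(\yr,\zz)\to H^k(\xr,\zz).$$
One can take the same $d_0$ for all nonsingular hypersurfaces $Y\subset\BP^{2k+1}$ of a given degree, with $L=\cO_Y(1)$.
\end{theo}

We turn to the second problem. In a smooth family of real surfaces over an interval, the set of parameters where a given class is algebraic is defined by Hodge conditions, so it is either countable or the whole interval. The same dichotomy holds for complex varieties over a curve, in any dimension, because Chow varieties are proper. It fails for real threefolds.

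\begin{theo}\label{theo wall}
For every sufficiently large odd $d$ there are a real form $V$ of degree $d$ and an $\varepsilon>0$ with the following properties. For real $t$ with $|t|<\varepsilon$, the threefold $X_t\subset\BP^5$ given by
$$x_0^2+x_1^2-x_2^2-x_3^2-x_4^2+t\,x_5^2=V(x_0,\dots,x_5)=0$$
is nonsingular, and $H_1(X_t(\BR),\zz)=\zz$. The nonzero class is algebraic for all $t\ge0$, and for at most countably many $t<0$.
\end{theo}

\noindent
These threefolds are all equivariantly diffeomorphic, and they have $H^2(X_t,\cO)=0$. So the conclusion of \cite{MvH} and \cite{BW} that algebraic homology is then a topological invariant does not extend to dimension three, even for very general varieties. In higher dimension the half-line can be replaced by any closed semialgebraic set, with no exceptional parameters.

\begin{theo}\label{theo univ}
Let $S\subset\BR^r$ be a closed semialgebraic set. There is a smooth projective family of sixfolds $W_t$, over a Zariski open subset of $\mathbb A^r_\BR$ containing $\BR^r$, such that for every $t\in\BR^r$ the variety $W_t$ is rational over $\BR$, and
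$$W_t\text{ is totally algebraic}\iff t\in S.$$
\end{theo}

To prove Theorems~\ref{theo main} and~\ref{theo ambient} we spread out a cycle over a family of hypersurfaces. Theorems of Green and Voisin \cite{Gr,Vo} and of Nori \cite{No} show that its class comes from the ambient variety up to torsion. The classes we are looking for lie in this torsion. We eliminate it over $\BC$, where all degenerations are available, by evaluating it on a torus that vanishes at a normal crossing point (Sections~\ref{sec torus} and~\ref{sec cycles}). We then return to $\BR$ by equivariant cohomology. The last step works for the family, although it fails for a single fibre.

The plan of detecting torsion classes at the generic point of a variety and then applying monodromy is due to Bloch and Esnault \cite{BE}, who use ordinary reduction modulo $p$. The use of a totally degenerate fibre for such a detection goes back to Gabber \cite{Ga}. The threefolds of Theorem~\ref{theo wall} are real forms of the sections of a quadric that were studied by Griffiths, see \cite{No}.

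Our method gives no information in codimension greater than $k$. In particular we do not determine $H_1^\alg$ for very general hypersurfaces of dimension at least $4$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equivariant cohomology}\label{sec equiv}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $G=\operatorname{Gal}(\BC/\BR)$, and let $\BZ(i)$ be the group $\BZ$ on which conjugation acts by $(-1)^i$. We need the following facts, for which see \cite{Kr}, \cite[\S\S2--3]{MvH} and \cite[\S1]{BW}. Let $X$ be a nonsingular real variety, not necessarily complete. A cycle $Z$ of codimension $i$ has a class
$$\cl(Z)\in H^{2i}(\xc;G,\BZ(i)).$$
It is compatible with pull-back, and its image in $H^{2i}(\xc,\BZ)$ is the usual class of $Z_\BC$. There is a homomorphism
$$\beta\colon H^{2i}(\xc;G,\BZ(i))\to H^i(\xr,\zz),$$
also compatible with pull-back, such that $\beta(\cl(Z))$ is the Borel--Haefliger class of $Z$.

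\begin{lem}\label{lem descent}
Let $(A,B)$ be a pair of $G$-manifolds with $H^q(A,B;\BZ)=0$ for $q\le n$. A class $z\in H^n(B;G,\BZ(i))$ extends to $A$ if its image in $H^n(B,\BZ)$ does. If moreover $H^{n+1}(A,B;\BZ)=0$, every $z$ extends.
\end{lem}

\begin{proof}
The obstruction is the coboundary of $z$ in $H^{n+1}(A,B;G,\BZ(i))$. By the Hochschild--Serre spectral sequence of the pair, this group injects into $H^{n+1}(A,B;\BZ)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The vanishing torus}\label{sec torus}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

From here until the end of Lemma~\ref{lem nori} all varieties are complex, and we identify them with their sets of complex points. Let $Y$ be connected, nonsingular and projective of dimension $m=2k\ge4$. Let $L$ be very ample and $d\ge m+1$, and let $U\subset|L^d|$ be the open set of nonsingular hypersurfaces.

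For $X\in U$ we have $H_q(Y,X;\BZ)=0$ when $q<m$. The groups
$$\Lambda=H_m(Y,X;\BZ)$$
form a local system on $U$. For $v,w\in\Lambda$, let $(v,w)$ be the intersection number of the boundaries $\partial v,\partial w\in H_{m-1}(X,\BZ)$. This form is alternating, since $m-1$ is odd.

We recall some Lefschetz theory, see \cite[\S\S5--7]{La}. A path from $X$ to a hypersurface with one node determines, up to sign, a \emph{thimble} $\Delta\in\Lambda$, whose boundary is the vanishing cycle. The thimbles generate $\Lambda$. They are conjugate up to sign under $\pi_1(U)$, because the hypersurfaces with one node form a connected set. The monodromy $\gamma_\Delta$ around the nodal hypersurface is supported in a Milnor ball, and acts by
\begin{equation}\label{eq PL}
\gamma_\Delta(v)=v\pm(v,\Delta)\,\Delta .
\end{equation}

Suppose that $X_s$ is a pencil in $|L^d|$, and that in a coordinate polydisc $B=\{|z_i|<r\}\subset Y$ we have
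\begin{equation}\label{eq nc}
X_s\cap B=\{z_1\cdots z_m=s\}.
\end{equation}
For $0<|s|<r^m$ this set retracts by deformation onto any of the $(m-1)$-dimensional tori
\begin{equation}\label{eq torus}
\{\,|z_i|=r_i\text{ for all }i,\ \ z_1\cdots z_m=s\,\},\qquad 0<r_i<r,\quad r_1\cdots r_m=|s|.
\end{equation}
Hence $H_m(B,X_s\cap B;\BZ)=\BZ$. If $X_s\in U$, the image of a generator is a class
$$\theta_s\in\Lambda_s=H_m(Y,X_s;\BZ).$$
It is defined up to sign and is locally constant in $s$.

\begin{lem}\label{lem pencil}
Let $U'\subset U$ be a nonempty Zariski open set. There is a pencil meeting $U'$ and satisfying \eqref{eq nc} such that, whenever $0<|s|<r^m$ and $X_s\in U$, there is a class $\sigma\in\Lambda_s$ with $(\theta_s,\sigma)=1$.
\end{lem}

\begin{proof}
Choose a point $p\in Y$ and sections $\ell_0,\dots,\ell_m$ of $L$ such that the functions $x_i=\ell_i/\ell_0$ are local coordinates centred at $p$. After rescaling $\ell_1,\dots,\ell_m$, they identify a neighbourhood of $p$ with the polydisc $\{|x_i|<2\}$. Put
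$$F=\ell_1\cdots\ell_m\,(\ell_0-\ell_1-\dots-\ell_m)\,\ell_0^{\,d-m-1},$$
and let $X_s=\{F=sF'\}$, where $F'=g\ell_0^d$ is a section of $L^d$ close to $\ell_0^d$. Then \eqref{eq nc} holds in the coordinates
$$z_1=x_1(1-x_1-\dots-x_m)/g,\qquad z_i=x_i\quad(i\ge2),$$
with a small radius $r$ independent of $F'$.

Take first $g=1$. Let $s_0\in(0,r^m)$ be a regular value of the function $\varphi=x_1\cdots x_m(1-\sum x_i)$ on $\BR^m$. The set
$$\Sigma=\{x\in\BR^m:\ x_i>0,\ \textstyle\sum x_i<1,\ \varphi(x)\ge s_0\}$$
is a compact manifold whose boundary lies in the nonsingular part of $X_{s_0}$. This boundary meets the torus \eqref{eq torus} with $r_i=s_0^{1/m}$ only at the point $z_1=\dots=z_m=s_0^{1/m}$. The intersection is transversal in $X_{s_0}$, since one tangent space is real and the other is purely imaginary.

Now perturb $F'$ slightly so that $X_{s_0}\in U'$. The manifold $\partial\Sigma$ and the torus move by small isotopies into the new $X_{s_0}$, and their intersection number is still $\pm1$. The first still bounds in the polydisc $\{|x_i|<2\}$. This gives $\sigma$ for $s=s_0$. The admissible values of $s$ form a connected set, so parallel transport gives $\sigma$ for all of them.
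\end{proof}

\begin{lem}\label{lem generate}
Let $\theta=\theta_s\in\Lambda=\Lambda_s$ be as in Lemma~\ref{lem pencil}.
\begin{enumerate}
\item The orbit of $\theta$ under $\pi_1(U)$ generates $\Lambda$.
\item A homomorphism $\Lambda\to\BQ$ invariant under a subgroup of finite index of $\pi_1(U)$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda'$ be the subgroup generated by the orbit. As the thimbles are conjugate up to sign, the ideal $I=\{a\in\BZ: a\Delta\in\Lambda'\}$ does not depend on the thimble $\Delta$. By \eqref{eq PL} it contains $(\theta,\Delta)$ for every $\Delta$. Since $\sigma$ is an integral combination of thimbles, $I$ contains $(\theta,\sigma)=1$. This proves (1).

By conjugacy again, for every $\Delta$ there is a $v$ with $(v,\Delta)\ne0$. A homomorphism as in (2) vanishes on $\gamma_\Delta^N(v)-v=\pm N(v,\Delta)\Delta$ for some $N>0$, hence on $\Delta$.
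\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Algebraic cycles}\label{sec cycles}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We keep the notation of the previous section. Let $T$ be a connected quasi-projective variety with a smooth morphism $T\to U$. Write $Y_T=Y\times T$, and let $\cX\subset Y_T$ be the induced family of hypersurfaces. For any abelian group $A$, the Leray spectral sequence gives
\begin{equation}\label{eq leray}
H^q(Y_T,\cX;A)=0\quad(q<m),\qquad H^m(Y_T,\cX;A)=\Hom(\Lambda,A)^{\pi_1(T)}.
\end{equation}

Choose an irreducible locally closed subvariety $T_1\subset T$ which is a finite \'etale covering of a nonempty Zariski open set $U'\subset U$. The map $\pi_1(U')\to\pi_1(U)$ is surjective, so the image of $\pi_1(T)$ has finite index in $\pi_1(U)$. By Lemma~\ref{lem generate}(2),
\begin{equation}\label{eq vanish}
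H^m(Y_T,\cX;\BQ)=H^m(Y_T,\cX;\BZ)=0.
\end{equation}

Let $\cZ\subset\cX$ be a closed subscheme, flat over $T$, with fibres of pure codimension $k$. Let $z\in H^m(\cX,\BZ)$ be its class.

\begin{prop}\label{prop integral}
If $z$ extends to a class in $H^m(Y_T,\BQ)$, then it extends to a class in $H^m(Y_T,\BZ)$.
\end{prop}

\begin{proof}
\emph{Step 1: the obstruction.}
Put $\cW=\cX\setminus\cZ$. The group $H^m(\cX,\cW;\BZ)$ is free on the components of $\cZ$, and it contains the class $z'$ of $\cZ$ with supports, which maps to $z$. Consider the exact sequence of the triple,
\begin{multline*}
H^m(Y_T,\cX;A)\to H^m(Y_T,\cW;A)\\ \to H^m(\cX,\cW;A)\to H^{m+1}(Y_T,\cX;A).
\end{multline*}
For $A=\BQ$ the first group is zero by \eqref{eq vanish}, and the last arrow kills $z'$ by hypothesis. So $z'$ is the image of a unique class
$$\zeta\in H^m(Y_T,\cW;\BQ).$$
By the sequence for $A=\BQ/\BZ$, the reduction of $\zeta$ modulo $\BZ$ is the image of a class $e\in H^m(Y_T,\cX;\BQ/\BZ)$.

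It suffices to prove that $e=0$. For then $\zeta$ comes from an integral class. The image of that class in the torsion-free group $H^m(\cX,\cW;\BZ)$ is $z'$, so its image in $H^m(Y_T,\BZ)$ extends $z$.

By \eqref{eq leray} we may regard $e$ as a locally constant family of homomorphisms $e_t\colon\Lambda_t\to\BQ/\BZ$. If a class $v\in\Lambda_t$ is represented by a chain $\Gamma$ in $Y\times\{t\}$ with boundary in $\cW$, then
\begin{equation}\label{eq value}
e_t(v)=\langle\zeta,\Gamma\rangle \bmod\BZ .
\end{equation}

\smallskip
\emph{Step 2: $\zeta$ is locally trivial at infinity.}
In this step the coefficients are rational, and we use the weight filtration $W_\bullet$ of \cite{De}. The group $H^m(Y_T,\cW)$ injects into $H^m(\cX,\cW)$, so it is pure of weight $m$. Let $\overline T$ be a nonsingular projective compactification of $T$. In the exact sequence
$$H^m(Y\times\overline T,\cW)\to H^m(Y_T,\cW)\to H^{m+1}(Y\times\overline T,Y_T)$$
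the last group has weights at least $m+1$, being cohomology with supports in a nonsingular variety. By strictness, $\zeta$ is the image of a class
$$\overline\zeta\in W_mH^m(Y\times\overline T,\cW).$$

Choose a nonsingular projective compactification $\overline\cW$ of $\cW$ such that the boundary $D=\bigcup D_j$ is a divisor with simple normal crossings, and the inclusion of $\cW$ extends to a morphism $f\colon\overline\cW\to Y\times\overline T$. Then $f^*\overline\zeta$ lies in $W_mH^m(\overline\cW,\cW)$. This space is the image of the Gysin map
$$\bigoplus_j H^{m-2}(D_j)\to H^m(\overline\cW,\cW);$$
this is the Poincar\'e dual of \cite[Prop.~8.2.5]{De}, applied to $\coprod D_j\to D$.

Every point of $\overline\cW$ has arbitrarily small polydisc neighbourhoods $\Omega$ such that each $D_j\cap\Omega$ is contractible or empty. Gysin maps commute with restriction to open sets, and $m-2>0$. Hence, for every such $\Omega$,
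\begin{equation}\label{eq local}
f^*\overline\zeta\ \text{ restricts to zero in }\ H^m(\Omega,\Omega\cap\cW).
\end{equation}

\smallskip
\emph{Step 3: shrinking the torus to a point of $\overline\cW$.}
Take the pencil $X_s$ given by Lemma~\ref{lem pencil} for the open set $U'$. Over a small punctured disc around $s=0$, the covering $T_1\to U'$ is a disjoint union of punctured discs. Take any one of them, with a coordinate $u$ such that $s=u^N$. It is a branch of an algebraic curve, so the map $u\mapsto c(u)\in T_1$ extends holomorphically across $u=0$ as a map to $\overline T$. For $w\in\BC^m$ near the origin, define
$$\psi(w)=\bigl((w_1^N,\dots,w_m^N),\ c(w_1\cdots w_m)\bigr)\in B\times\overline T .$$

If $w_1\cdots w_m\neq0$ then $\psi(w)\in\cX$. These points fill open subsets of fibres of $\cX\to T$, so they do not all lie in $\cZ$. Hence there is a nonzero holomorphic germ $\phi$ such that $\psi(w)\in\cW$ whenever $\phi(w)\ne0$. Fix an embedding $\overline\cW\subset\BP^M$. The map $\cW\to\BP^M$ is algebraic, so its composite with $\psi$ has the form $(\phi_0:\dots:\phi_M)$, for holomorphic germs $\phi_j$ that are not all zero.

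Choose positive real numbers $a_1,\dots,a_m$ linearly independent over $\BQ$, and let
$$\mathbb T_\rho=\{w:\ |w_i|=\rho^{a_i}\text{ for all }i\}.$$
A nonzero holomorphic germ has a unique term $b\,w^\alpha$ for which $\sum a_i\alpha_i$ is minimal. As $\rho\to0$, the germ equals $b\,w^\alpha(1+o(1))$ uniformly on $\mathbb T_\rho$. Applying this to $\phi$, we see that $\psi(\mathbb T_\rho)\subset\cW$ for small $\rho$. Next, divide the $\phi_j$ by one of them for which this minimum is least. Each quotient tends uniformly to a constant on $\mathbb T_\rho$. So the sets $\psi(\mathbb T_\rho)$ converge to a single point $q\in\overline\cW$, and $f(q)=\psi(0)$.

Let $B'$ be a contractible neighbourhood of $c(0)$ in $\overline T$. Let $\Omega$ be a neighbourhood of $q$ as in \eqref{eq local}, with $f(\Omega)\subset B\times B'$. Fix $\rho$ so small that $\psi(\mathbb T_\rho)\subset\Omega\cap\cW$, and put
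$$u=\rho^{a_1+\dots+a_m},\qquad s=u^N,\qquad t=c(u).$$
Let $\tau\subset X_s\times\{t\}$ be the torus \eqref{eq torus} with radii $r_i=\rho^{Na_i}$. It is contained in $\psi(\mathbb T_\rho)$, since the $N$-th roots $w_i$ of the $z_i$ can be chosen with product $u$.

The torus $\tau$ bounds a chain $\Gamma$ in $B\times\{t\}$, which represents $\pm\theta_s$. It also bounds a chain $\Gamma'$ in $\Omega$. The cycle $\Gamma-f_*\Gamma'$ lies in the contractible set $B\times B'$, so it is a boundary. By \eqref{eq local},
$$\langle\zeta,\Gamma\rangle=\langle\overline\zeta,\Gamma\rangle=\langle f^*\overline\zeta,\Gamma'\rangle=0 .$$
Thus $e_t(\theta_s)=0$ by \eqref{eq value}. By local constancy the same holds at every point of our punctured disc, and the disc was arbitrary.

\smallskip
\emph{Step 4: monodromy.}
Fix a small $s\ne0$. We have shown that $e_t(\theta_s)=0$ for all the points $t\in T_1$ above $s$. The group $\pi_1(U')$ permutes the homomorphisms $e_t\colon\Lambda_s\to\BQ/\BZ$ attached to these points, and it surjects onto $\pi_1(U)$. So each $e_t$ vanishes on the whole orbit of $\theta_s$. By Lemma~\ref{lem generate}(1), $e_t=0$. As $T$ is connected, $e=0$.
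\end{proof}

The hypothesis of the proposition is supplied by known results.

\begin{lem}\label{lem nori}
The class $z$ extends to $H^m(Y_T,\BQ)$ in each of the following cases.
\begin{enumerate}
\item $d\ge d_0$, where $d_0\ge m+1$ depends only on $m$ and on a bound for the Castelnuovo--Mumford regularity of the sheaves $\Omega^i_Y$.
\item $Y=\BP^{2k}$, $L=\cO(1)$ and $d\ge2k+2$.
\end{enumerate}
\end{lem}

\begin{proof}
Nori's connectivity theorem \cite{No} states that for $d\ge d_0$ and every smooth morphism $T\to U$ one has $H^q(Y_T,\cX;\BQ)=0$ for $q\le2(m-1)$. That $d_0$ can be taken as in (1) is the effective form of the theorem \cite{Pa,Na}. Since $m+1\le2(m-1)$, this gives (1).

For (2) we use the theorem of Green and Voisin \cite{Gr}, \cite[Ch.~7]{Vo}: on a very general hypersurface in $\BP^{2k}$ of degree $d\ge2+4/(k-1)$, the Abel--Jacobi invariant of every homologically trivial cycle of codimension $k$ is torsion. Let $\delta$ be the degree of the fibres of $\cZ$, and let $H$ be the hyperplane class. The cycle $d\cZ-\delta H^k$ is homologically trivial on the fibres. Its normal function is torsion at very general points of $T$, so by Baire's theorem a nonzero multiple of it vanishes.

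The class of the normal function in $H^1(T,R^{m-1}\BQ)$ is the corresponding Leray component of the class of the cycle \cite[\S8.2]{Vo}. Hence $dz-\delta H^k$ lies in the second step of the Leray filtration of $H^m(\cX,\BQ)$. The graded pieces of this step are the groups $H^p(T,R^{m-p}\BQ)$ with $p\ge2$. By the Lefschetz hyperplane theorem they are the same for $\cX$ and for $Y_T$. So $dz-\delta H^k$ extends rationally to $Y_T$, and then so does $z$.
\end{proof}

\begin{remark}
For $Y=\BP^4$, Proposition~\ref{prop integral} and Lemma~\ref{lem nori} contain the divisibility of $\delta$ by $d$ conjectured in \cite{GH}. We use the complex statement only as a tool and claim no priority for it.
\end{remark}

We now return to real varieties.

\begin{theo}\label{theo equiv}
Let $Y$, $L$ and $K_0$ be as in the introduction, with $\dim Y=2k\ge4$, and let $d$ satisfy one of the conditions of Lemma~\ref{lem nori}. Let $X\in|L^d|$ be a very general real hypersurface. Then for every cycle $Z$ of codimension $i\le k$ on $X$, the class $\cl(Z)$ is the restriction of a class in $H^{2i}(\yc;G,\BZ(i))$.
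\end{theo}

\begin{proof}
For $i<k$ this follows from Lemma~\ref{lem descent}, because $H^q(\yc,\xc;\BZ)=0$ for $q\le2i+1$.

Let $i=k$. We may assume that $Z$ is a subvariety. As $X$ is very general, its coordinates generate over $K_0$ a subfield of $\BR$ isomorphic to the function field of $|L^d|$. The subvariety $Z$ is defined over a finitely generated extension $K\subset\BR$ of this field. Hence we can find a nonsingular affine $K_0$-variety $T_0$ with function field $K$, a smooth morphism $T_0\to U$, and a flat family of subschemes over $T_0$ whose generic fibre is the model of $Z$ over $K$.

The inclusion $K\subset\BR$ defines a point $t\in T_0(\BR)$. Let $T$ be the component of $T_0\otimes\BR$ containing $t$. It is geometrically connected, since it has a real point. We obtain real families $\cZ\subset\cX\subset Y_T$ whose fibres at $t$ are $Z\subset X\subset Y$.

By Lemma~\ref{lem nori} and Proposition~\ref{prop integral}, the class of $\cZ_\BC$ in $H^{2k}(\cX(\BC),\BZ)$ extends to $Y_T(\BC)$. By \eqref{eq leray} and \eqref{eq vanish},
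$$H^q(Y_T(\BC),\cX(\BC);\BZ)=0\qquad\text{for } q\le2k.$$
Lemma~\ref{lem descent} now shows that $\cl(\cZ)$ extends to a class in $H^{2k}(Y_T(\BC);G,\BZ(k))$. Restricting to the fibre over $t$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{theo main} and~\ref{theo ambient}]
Apply $\beta$ to Theorem~\ref{theo equiv}. We find that for $i\le k$ every class in $H^i_\alg(\xr,\zz)$ extends to $\yr$. The regularity of the sheaves $\Omega^i_Y$ is bounded as $Y$ runs through a smooth projective family over a base of finite type, so $d_0$ can be taken constant in such a family. This proves Theorem~\ref{theo ambient}.

For Theorem~\ref{theo main} take $Y=\BP^{2k}$ and $K_0=\BQ$. The group $H^i(\BP^{2k}(\BR),\zz)$ is generated by $h^i$, which is algebraic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor main}]
Since $M$ bounds a compact domain in $\BR^4$, it is the transversal zero set of a smooth function on $\BP^4(\BR)$. By the Weierstrass theorem this function can be approximated in the $C^1$ topology by $F/(\sum x_i^2)^{d/2}$, where $F$ is a form of even degree $d\ge6$. We may take the coefficients of $F$ algebraically independent. Then $X=\{F=0\}$ is nonsingular and $\xr$ is isotopic to $M$, so $h$ vanishes on $\xr$. Apply Theorem~\ref{theo main}.
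\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Deformations}\label{sec def}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We will construct threefolds whose algebraic homology records whether a polynomial has a real root. Fix an even integer $n\ge2$. Let $P(x_4,x_5)$ be a real form of degree $n$ in which $x_4^n$ has coefficient $1$. By a root of $P$ we mean a root of $P(x,1)$. Let $Y_P\subset\BP^5$ be the hypersurface
$$x_0^n+x_1^n=x_2^n+x_3^n+P(x_4,x_5).$$
It is nonsingular when the roots of $P$ are simple. For $P_0=x_4^n$ it is a cone, singular only at its vertex. Fix an odd integer $d\ge d_0$, where $d_0$ is given by Theorem~\ref{theo ambient} for hypersurfaces of degree $n$ in $\BP^5$. For a real form $V$ of degree $d$ put
$$X(P,V)=Y_P\cap\{V=0\}.$$

Take first $V^*=x_5(x_0^2+\dots+x_5^2)^{(d-1)/2}$. The real part of $X(P_0,V^*)$ is
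$$M=\{x_5=0,\ \ x_0^n+x_1^n=x_2^n+x_3^n+x_4^n\}\ \cong\ (S^1\times S^2)/\pm1,$$
and the two equations have independent differentials along $M$. The manifold $M$ is an $S^2$-bundle over the circle, so $H_i(M,\zz)=\zz$ for $0\le i\le3$. The class $h$ is nonzero on $M$, since the corresponding double covering $S^1\times S^2$ is connected.

Call a pair $(P,V)$ \emph{admissible} if $X(P,V)$ is a nonsingular threefold whose real part is isotopic to $M$ in $\BP^5(\BR)$. This is an open condition. By Bertini's theorem, $(P_0,V)$ is admissible for all $V$ in a nonempty open set of forms close to $V^*$.

Let $(P,V)$ be admissible and $X=X(P,V)$. The groups $H_0$ and $H_3$ of $\xr$ are algebraic, and so is $H_2$, which is generated by the dual of $h$. Therefore $X$ is totally algebraic if and only if the generator $\gamma$ of $H_1(\xr,\zz)$ is algebraic. Note that $\langle h,\gamma\rangle=1$.

\begin{lem}\label{lem root}
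Let $(P,V)$ be admissible and $X=X(P,V)$.
\begin{enumerate}
\item If $P$ has a real root, then $X$ is totally algebraic.
\item Suppose that the roots of $P$ are simple and nonreal, and that the coefficients of $V$ are algebraically independent over the field generated by those of $P$. Then $H_1^\alg(\xr,\zz)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\lambda$ is a real root, then $Y_P$ contains the real plane $x_0=x_2$, $x_1=x_3$, $x_4=\lambda x_5$. As $d$ is odd, $X$ contains a real curve of odd degree lying in this plane. The value of $h$ on the class of a real curve is its degree modulo $2$, so this curve represents $\gamma$.

In case (2) the form $P$ is positive definite. Hence $x_0$ and $x_1$ have no common zero on $Y_P(\BR)$. So on $Y_P(\BR)$ the class $h$ is pulled back from $\BP^1(\BR)$, and $h^2=0$. Suppose that $\gamma$ is algebraic. The hypersurface $X\subset Y_P$ is very general, so by Theorem~\ref{theo ambient} the dual of $\gamma$ is the restriction of a class $y\in H^2(Y_P(\BR),\zz)$. The class of $\xr$ in $Y_P(\BR)$ is dual to $dh=h$. Therefore
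$$1=\langle h,\gamma\rangle=\langle h\cup y,[\xr]\rangle=\langle h^2\cup y,[Y_P(\BR)]\rangle=0,$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo wall}]
Take $n=2$ and $P_t=x_4^2-tx_5^2$. Choose $V$ with coefficients algebraically independent over $\BQ$ such that $(P_0,V)$ is admissible. Then $(P_t,V)$ is admissible for small $|t|$, and $X_t=X(P_t,V)$. For $t\ge0$ apply Lemma~\ref{lem root}(1). For $t<0$, part (2) applies whenever $t$ is transcendental over the field generated by the coefficients of $V$. This excludes only countably many $t$.
\end{proof}

For the last theorem we need the behaviour of algebraic homology under blowing up. Recall that algebraic cohomology classes of nonsingular projective varieties are stable under products, pull-back and push-forward, see \cite{BH} or \cite[\S1]{BW}.

\begin{lem}\label{lem blow}
Let $C\subset\BP^5\times\BP^1$ be a disjoint union of nonsingular real threefolds, and let $W$ be the blow-up along $C$. Then $W$ is totally algebraic if and only if every component of $C$ is.
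\end{lem}

\begin{proof}
Let $j\colon E\to W$ be the inclusion of the exceptional divisor and $p\colon E\to C$ its projection, which is a $\BP^2$-bundle. Let $\xi\in H^1_\alg(E(\BR),\zz)$ be the class of the normal bundle of $E$. The cohomology of $W(\BR)$ is generated by the classes coming from $\BP^5\times\BP^1$ and the classes $j_*(\xi^a\cup p^*c)$ with $c\in H^*(C(\BR),\zz)$. This gives one implication. The other follows from the formula
$$c=p_*(\xi^2\cup p^*c)=p_*(\xi\cup j^*j_*p^*c).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo univ}]
By the finiteness theorem \cite[Th.~2.7.2]{BCR} we can write
$$\BR^r\setminus S=\bigcup_{b}\ \{t:\ f_{b1}(t)<0,\dots,f_{bl}(t)<0\},$$
where $b$ runs through a nonempty finite set, $l\ge1$, and the $f_{bi}$ are polynomials. Let $K_1$ be the field generated by their coefficients. Replacing each $f_{bi}$ by $f_{bi}/(1+f_{bi}^2)$, we may assume that the $f_{bi}$ are rational functions over $K_1$, regular and bounded on $\BR^r$.

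Put $n=2l$ and choose $d$ as above. Choose forms $V_0,\dots,V_r$ such that each $(P_0,V_a)$ is admissible, and such that all their coefficients together are algebraically independent over $K_1$. For a rational number $\varepsilon>0$ let
$$P_{b,t}=\prod_{i=1}^l\Bigl((x_4-i\varepsilon x_5)^2-\varepsilon^2f_{bi}(t)\,x_5^2\Bigr).$$
If $\varepsilon$ is small enough, then $(P_{b,t},V_a)$ is admissible for all $a$, $b$ and $t\in\BR^r$.

Choose distinct points $p_{ab}\in\BP^1(\BR)$, and let $W_t$ be the blow-up of $\BP^5\times\BP^1$ along
$$\bigsqcup_{a,b}\ X(P_{b,t},V_a)\times\{p_{ab}\}.$$
The $W_t$ form a smooth projective family over a Zariski open subset of $\mathbb A^r_\BR$ containing $\BR^r$, and they are rational.

If $t\in S$, then for each $b$ some $f_{bi}(t)$ is nonnegative, so $P_{b,t}$ has a real root. By Lemmas~\ref{lem root}(1) and~\ref{lem blow}, $W_t$ is totally algebraic.

If $t\notin S$, there is a $b$ such that all the $f_{bi}(t)$ are negative. The roots of $P_{b,t}$ are then the numbers $\varepsilon\bigl(i\pm\sqrt{f_{bi}(t)}\bigr)$ for $i=1,\dots,l$. They are nonreal and distinct. We claim that for some $a$ the coefficients of $V_a$ are algebraically independent over $K_1(t)$. Let $\nu$ be the number of coefficients of a form of degree $d$. If the claim were false, the field generated by $t$ and all these coefficients would have transcendence degree over $K_1$ at most
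$$r+(r+1)(\nu-1)<(r+1)\nu,$$
contrary to the choice of the $V_a$. For such an $a$, Lemma~\ref{lem root}(2) shows that $X(P_{b,t},V_a)$ is not totally algebraic. By Lemma~\ref{lem blow}, neither is $W_t$.
\end{proof}

\end{document}
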